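\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}
\newcommand{\sP}{\mathcal P}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\codim}{codim}
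\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stable pairs and Bridgeland stability]{Stable pairs and Bridgeland stability in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
Gholampour, Jiang and Lo showed that limit stable pairs with 2-dimensional support on a 4-fold form a moduli space of polynomial stable complexes. We prove that they form a moduli space of Bridgeland stable complexes, and we do so on every nonsingular complex projective variety. The result holds for limit stable pairs and $\PT_q$ pairs supported in codimension at least 2, and for every value of Le Potier's stability parameter in codimension at least 3. Examples show that neither bound can be lowered.

The proof applies in every rank. Each of Bayer's polynomial stability conditions with rational polarization and twist has, in any given numerical class, the same semistable objects as some Bridgeland stability condition.
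\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A stable pair of Pandharipande and Thomas \cite{PT} can be viewed in two ways. As a sheaf $F$ with a section $s$, it is a point of one of Le Potier's projective moduli spaces \cite{LeP}. As a complex $[\sO_X\to F]$, it is an object of the derived category with trivial determinant. Pandharipande and Thomas suggested that these complexes should be the stable objects of a stability condition in the sense of Bridgeland \cite{Br}, so that their relation to ideal sheaves would be a wall-crossing. Such stability conditions were not then available, and Bayer \cite{Ba} obtained this picture for an asymptotic substitute, \emph{polynomial stability}.

Gholampour, Jiang and Lo \cite{GJL} passed from curves on 3-folds to surfaces on 4-folds. Their main theorem identifies the moduli space of limit stable pairs, for $\dim F=2$ and $\dim X=4$, with a moduli space of polynomial stable complexes. Bae, Kool and Park \cite{BKP} proved this for $\dim F=2$ and $\dim X\ge4$, and also for their intermediate notion of $\PT_0$ pairs. For finite values of Le Potier's parameter, Cao and Toda \cite{CT} treated 1-dimensional pairs on Calabi--Yau 4-folds as complexes.

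Less is known for Bridgeland stability. Jardim, Lo, Maciocia and Martinez \cite{JLMM} realized the DT/PT wall on a class of 3-folds. Li \cite{Li} has since constructed Bridgeland stability conditions on all nonsingular projective varieties (see also \cite{LLL}). Along certain rays in Li's family, Xu \cite{Xu} showed that the objects which are semistable for all large parameters are the Gieseker semistable sheaves, and announced a comparison at individual parameters.

The main result of this paper (\emph{Theorem \ref{thm_pairs}}) concerns a nonsingular projective variety $X$ of any dimension. It says that $(F,s)\mapsto[\sO_X\to F]$ identifies each of the following, in any fixed class, with the moduli stack of \emph{Bridgeland} semistable complexes with trivial determinant for a suitable stability condition:
\begin{itemize}
\item limit stable pairs, and more generally $\PT_q$ pairs, with $\codim F\ge2$;
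\item $\delta$-semistable pairs, for any parameter $\delta$, with $\codim F\ge3$.
\end{itemize}
Strictly semistable pairs are included. The statement fails in codimension 1, and it fails for some $\delta$ in codimension 2 (\S\ref{sec_examples}).

In \S\ref{sec_pairs} we express the stability of pairs through a lexicographic order on a category of perverse coherent sheaves. Bayer's polynomial stability in a fixed class has the same form. Our method therefore shows that it too agrees with a Bridgeland stability condition, class by class, for all ranks, perversities and stability vectors (\emph{Theorem \ref{thm_poly}}). This covers the higher rank objects of \cite{GJL} with no coprimality assumption. As in \cite{GJL}, the polarization and the twisting class are rational. We do not treat the real polarizations and complex twists that \cite{Ba} also allows.

In \S\ref{sec_family} we deform Li's stability conditions to a family indexed by real-rooted polynomials, and we bound the stable factors of an object uniformly over the family. Two ideas here come from Li's work \cite{Li2,Li}: one moves the real part of a central charge while fixing the imaginary part, and one compares a stability condition with its twist by $\sO(1)$. The quadratic form in Proposition \ref{prop_mult} is modeled on Liu's \cite{Liu}.

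In \S\ref{sec_limits} we let the roots of the polynomial tend to zero at very different speeds. A given class meets no wall far along such a path, and the limit is the prescribed lexicographic stability (\emph{Theorem \ref{thm_lex}}). The main theorems are deduced in \S\ref{sec_moduli}.

\section{Stable pairs and 2-term complexes}\label{sec_pairs}

Throughout, $X$ is a nonsingular connected complex projective variety of dimension $n\ge1$, with an ample line bundle $\omega$ and numerical Grothendieck ring $\Lambda$. Fix $U\in A^*(X)_{\bb Q}$ with constant term 1, and put
\[
\chi_w(t):=\int_Xe^{t\omega}\Ch(w)\,U\in\bb Q[t]_{\le n}\qquad(w\in\Lambda).
\]
Whenever we discuss pairs we take $U=\td X$, so that $\chi_F$ is the Hilbert polynomial. Polynomials are compared at $t\gg0$.

\subsection{Moduli of pairs}
Let $\alpha\in\Lambda$ be the class of a $d$-dimensional sheaf, and consider pairs $(F,s)$ with $[F]=\alpha$ and $s\in H^0(F)$. For an integer $q\ge-1$, we call $(F,s)$ a \emph{$\PT_q$ pair} if $F$ has no nonzero subsheaf of dimension $\le q$ and $\dim\coker s\le q$ (cf.\ \cite{BKP}). The case $q=-1$ gives the Hilbert scheme, and $q=d-1$ gives the \emph{limit stable pairs}.

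Let $r(\cdot)$ be the coefficient of $t^d$ in the Hilbert polynomial. Let $\delta\in\bb Q[t]$ have positive leading coefficient, and set $\mu:=(\chi_\alpha+\delta)/r(\alpha)$. For $F'\subset F$ put $\nu(F')=1$ if $s\in H^0(F')$, and $\nu(F')=0$ otherwise. The pair is \emph{$\delta$-semistable} if $F$ is pure and
\begin{equation}\label{eq_delta}
\chi_{F'}+\nu(F')\,\delta\le r(F')\,\mu\qquad\text{for all }F'\subset F.
\end{equation}
It is \emph{$\delta$-stable} if moreover the inequality is strict for $0\ne F'\ne F$. It suffices to test saturated subsheaves. If $\deg\delta\ge d$, a comparison of leading coefficients shows that both notions are limit stability. We write $P_q(X,\alpha)$ and $P^\delta(X,\alpha)$ for the stacks of flat families of $\PT_q$ pairs and of $\delta$-semistable pairs.

\subsection{Families of pairs and of complexes}
We place the complex $I=[\sO_X\to F]$ in degrees $0$ and $1$. The next Proposition is a version of \cite[Theorem 2.7]{PT} and of its extensions in \cite{GJL,BKP}, with no stability condition imposed.

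\begin{prop}\label{prop_family}
Let $S$ be a scheme of finite type over $\bb C$. Then $(F,s)\mapsto[\sO\to F]$ is an equivalence between the following groupoids:
\begin{enumerate}[\rm(i)]
\item $S$-flat pairs on $X\times S$ whose fibers have $\codim F\ge2$ and $\codim\coker s\ge3$;
\item perfect complexes $I$ on $X\times S$ with a trivialization of $\det I$, whose derived fibers lie in $D^{[0,1]}(X)$, with $H^0$ torsion free of rank 1 and $\codim H^1\ge3$.
\end{enumerate}
\end{prop}

\begin{proof}
If a closed subset $Y\subset X\times S$ has codimension $\ge c$ in every fiber, then $\mathcal H^i_Y(\sO)=0$ for $i<c$. Hence morphisms $K\to\sO$ with $K\in D^{\le c-2}$ extend uniquely across $Y$. The same holds on open subsets of $X\times S$.

Let $I$ be a perfect complex with fibers as in (ii). Then $I\in D^{\le1}$, and the support of $H^1(I)$ has fiberwise codimension $\ge3$. On its complement $\Omega'$, the complex $I$ is an $S$-flat sheaf \cite[Lemma 3.31]{Hu}. Let $\Omega\subset\Omega'$ be the locus where this sheaf is invertible. Its complement has fiberwise codimension $\ge2$. Extending first to $\Omega'$ and then to $X\times S$, we get $\Hom(I,\sO)=\Hom(I|_\Omega,\sO_\Omega)$. Since $I|_\Omega=\det I|_\Omega$, a trivialization of $\det I$ is the same as a morphism $\iota\colon I\to\sO$ that is invertible on $\Omega$.

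A pair as in (i) gives such a morphism, because a map of line bundles that is invertible in fiberwise codimension 1 is invertible. Conversely, given $\iota$, let $F$ be its cone. On each fiber $H^0(\iota)$ is injective, so the fibers of $F$ are sheaves. Thus $F$ is a flat sheaf, and $\sO\to F$ is as in (i).

The functor is faithful: two morphisms $F\to F'$ inducing the same morphism of complexes differ by one that factors through $\sO$, and $\Hom(F,\sO)=0$. Finally, let $h\colon I\to I'$ be an isomorphism with $\iota'h=\iota$. Complete it to an isomorphism of triangles by $g\colon F\to F'$, and let $h_g\colon I\to I'$ be the chain map defined by $g$. Then $h-h_g$ vanishes on $F[-1]$, so it equals $k\iota$ for some $k\colon\sO\to I'$. From $\iota'k\iota=0$ we get $\iota'k=0$. Hence $k=0$, as $\Hom(\sO,F'[-1])=0$.
\end{proof}

\subsection{Lexicographic stability}
For $E\in D^b(X)$ and a point $\xi\in X$, not necessarily closed, put
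\begin{align*}
\tp_\xi E&:=\sup\{i:H^i(E\otimes^Lk(\xi))\ne0\},\\
\dep_\xi E&:=\codim\xi+\inf\{i:H^i(E\otimes^Lk(\xi))\ne0\}=\inf\{i:\Ext^i(k(\xi),E_\xi)\ne0\}.
\end{align*}
A \emph{perversity} is a function $p\colon\{0,\dots,n\}\to\bb Z$ with $p(d-1)-p(d)\in\{0,1\}$. It defines a bounded t-structure with heart $\sA^p$ \cite{AB}, given by
\[
D^{p,\le0}=\{E:\tp_\xi E\le p(\dim\xi)\ \forall\xi\},\qquad
D^{p,\ge1}=\{E:\dep_\xi E>p(\dim\xi)\ \forall\xi\}.
\]

\begin{defn}\label{def_datum}
A \emph{datum} $(\varphi,L)$ consists of real numbers $\varphi_0,\dots,\varphi_n$ with $0<\varphi_{d-1}-\varphi_d<1$, and linear forms $L_n,L_{n-1},\dots,L_{-n}$ on $\bb R[t]_{\le n}$. For $0\le d\le n$ we require that $L_d(t^e)=0$ for $e<d$, and that $L_d(t^d)$ be a positive multiple of $\sin\pi\varphi_d$.
\end{defn}

We call $d$ \emph{resonant} if $\varphi_d\in\bb Z$. Two consecutive indices are never both resonant. Write $L(w)=(L_n(\chi_w),\dots,L_{-n}(\chi_w))$, and $L(w)\succ0$ if the first nonzero entry is positive. The datum gives two perversities and a category:
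\[
p^-(d):=\lceil\varphi_d\rceil-1,\qquad p^+(d):=\lfloor\varphi_d\rfloor,\qquad
\sC:=D^{p^+,\le0}\cap D^{p^-,\ge1}.
\]

\begin{defn}
A nonzero $E\in\sC$ is \emph{$L$-semistable} if $L(E)=0$ and $L(E')\preceq0$ for every exact triangle $E'\to E\to E''$ with nonzero $E',E''\in\sC$. It is \emph{$L$-stable} if all these inequalities are strict.
\end{defn}

A \emph{cut} is a triple $(\sD_+,\sD_0,\sD_-)$ of extension closed subcategories of $D^b(X)$ with the following properties. There are no nonzero morphisms from an earlier one to a later one, $\lra{\sD_+,\sD_0}[1]\subset\sD_+$, and every $E$ has a filtration with successive factors $E_+\in\sD_+$, $E_0\in\sD_0$, $E_-\in\sD_-$. Then $\sD_+$ and $\lra{\sD_+,\sD_0}$ are aisles of t-structures, so the factors are unique. The cut of a Bridgeland stability condition $(Z,\sP)$ is $(\sP(>0),\sP(0),\sP(<0))$.

\begin{lem}\label{lem_cut}
Suppose that a cut and a datum satisfy
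\begin{enumerate}[\rm(a)]
\item $D^{p^-,\le0}\subset\sD_+$ and $D^{p^+,\ge1}\subset\sD_-$;
\item $L=0$ on $\sD_0$, and $L\succ0$ on the nonzero objects of $\sD_+\cap\sD_-[1]$.
\end{enumerate}
Then the $L$-semistable objects are the nonzero objects of $\sD_0$. Such an object is $L$-stable if and only if it is not an extension of two nonzero objects of $\sD_0$.
\end{lem}

\begin{proof}
Taking orthogonals in (a) gives $\lra{\sD_+,\sD_0}\subset D^{p^+,\le0}$ and $\lra{\sD_0,\sD_-}\subset D^{p^-,\ge1}$. In particular $\sD_0\subset\sC$. Rotating the truncation triangles shows that $E_\pm\in\sC$ whenever $E\in\sC$. Since $p^+\le p^-+1$, we have $\sC[1]\subset\sD_+$ and $\sC[-1]\subset\sD_-$. So for $E\in\sC$, (b) gives $L(E_+)\succ0$ unless $E_+=0$, and $L(E_-)\prec0$ unless $E_-=0$.

If $E$ is $L$-semistable, it follows that $E_+=0$, and then $E_-=0$. Conversely, let $E\in\sD_0$ and let $E'\to E\to E''$ be a triangle in $\sC$. From $E''[-1]\in\sD_-$ and $E'[1]\in\sD_+$ we get $E'_+=0=E''_-$. Hence $L(E')\preceq0$, with equality exactly when $E',E''\in\sD_0$.
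\end{proof}

\subsection{Lexicographic stability and stable pairs}

\begin{prop}\label{prop_pairs}
Let $\alpha$ be the class of a $d$-dimensional sheaf and $v=[\sO_X]-\alpha$. Consider either of the cases
\begin{enumerate}[\rm(A)]
\item $d\le n-2$ and $-1\le q\le n-3$;
\item $d\le n-3$ and $\deg\delta<d$.
\end{enumerate}
There is a datum with $L(v)=0$ whose (semi)stable objects of class $v$ and trivial determinant are the complexes of $\PT_q$ pairs in case {\rm(A)}, and of $\delta$-(semi)stable pairs in case {\rm(B)}.
\end{prop}

\begin{proof}
In case (A) put $q'=q$. In case (B) put $q=d-1$ and $q'=d$. Choose $\varphi$ with $\varphi_n=0$, with $\varphi_e\in(0,1)$ for $q'<e<n$ and $\varphi_e\in(1,2)$ for $e\le q$, and with $\varphi_d=1$ in case (B). Then $\sC$ consists of the $E\in D^{[0,1]}(X)$ such that $H^0(E)$ is torsion free, $\dim H^1(E)\le q'$, and $\Hom(G[-1],E)=0$ for all sheaves $G$ of dimension $\le q$.

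For $I=[\sO_X\to F]$ and $\dim G\le n-2$ we have $\Ext^{\le1}(G,\sO_X)=0$, and so
\begin{equation}\label{eq_hom}
\Hom(G[-1],I)=\Hom(G,F).
\end{equation}
By Proposition \ref{prop_family}, the objects of $\sC$ with class $v$ and trivial determinant therefore come from $\PT_q$ pairs in case (A), and from arbitrary pairs with $F$ pure in case (B).

Let $\tilde\chi_w=\chi_w-\rk(w)\chi_v$ in case (A). In case (B), subtract in addition the multiple of $\mu$ that removes the coefficient of $t^d$. Let $L_e(\chi_w)$ be $\sin\pi\varphi_e$ times the coefficient of $t^e$ in $\tilde\chi_w$, and let $L_e=0$ for $e<0$. This is a datum with $L(v)=0$.

In case (A) all nonzero objects of $\sC$ have positive rank, so those of class $v$ are $L$-stable.

In case (B) the rank 0 objects of $\sC$ are the $G[-1]$ with $G$ pure of dimension $d$, and $L(G[-1])$ has the sign of $\chi_G-r(G)\mu$. A triangle in $\sC$ with middle term $I$ has such an object at one end.

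A morphism $G[-1]\to I$ is given by some $g\colon G\to F$, by \eqref{eq_hom}. The sheaf $H^0$ of its cone contains $\ker g$. So the cone lies in $\sC$ exactly when $g$ is the inclusion of a saturated subsheaf, and the resulting inequality is $\chi_G\le r(G)\mu$.

A morphism $I\to G[-1]$ is given by some $g\colon F\to G$ with $gs=0$. Its fiber $[\sO_X\to F\to G]$ lies in $\sC$ exactly when $g$ is surjective. The resulting inequality $\chi_G\ge r(G)\mu$ says that $\chi_{F'}+\delta\le r(F')\mu$ for $F'=\ker g$.

Together these are the inequalities \eqref{eq_delta} for saturated subsheaves, and the strict versions also correspond.
\end{proof}

\subsection{Lexicographic stability and polynomial stability}
Let $\rho_0,\dots,\rho_n\in\bb C^*$ satisfy $\Im(\rho_d/\rho_{d+1})>0$. Let $p$ be a perversity such that each $(-1)^{p(d)}\rho_d$ has argument in $(0,\pi]$. By \cite[Theorem 3.2.2]{Ba}, the heart $\sA^p$ and the central charge
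\begin{equation}\label{eq_bayer}
Z^{\rm pol}(w)(m)=\sum_{d=0}^n\rho_d\,m^d\int_X\omega^d\Ch(w)\,U
\end{equation}
define a polynomial stability condition. Its slicing $\sP^{\rm pol}$ is indexed by germs of phase functions at $m=\infty$.

\begin{prop}\label{prop_poly}
Let $v\in\Lambda$ with $Z^{\rm pol}(v)\ne0$, and let $\phi$ be a phase function of $Z^{\rm pol}(v)$. There is a datum with $L(v)=0$ whose (semi)stable objects are the polynomial (semi)stable objects of phase $\phi$.
\end{prop}

\begin{proof}
Put $\psi_d=p(d)+\frac1\pi\arg((-1)^{p(d)}\rho_d)$, so that $0<\psi_{d-1}-\psi_d<1$. Let $\varphi_d=\psi_d-\phi(\infty)$. Let $L_d(\chi_w)$ be the coefficient of $m^{d+\deg\chi_v}$ in $\Im\big(\overline{Z^{\rm pol}(v)}\,Z^{\rm pol}(w)\big)$. This is a datum, and the cut $(\sP^{\rm pol}(\succ\phi),\sP^{\rm pol}(\phi),\sP^{\rm pol}(\prec\phi))$ satisfies Lemma \ref{lem_cut}(b).

For a constant $c$ with all $\psi_d-c\notin\bb Z$, put $p_c(d)=\lfloor\psi_d-c\rfloor$. We claim that $\sP^{\rm pol}(\succ c)=D^{p_c,\le0}$. After a shift we may assume $0\le c<1$. Then $p-1\le p_c\le p$, so $\sA^{p_c}$ is the tilt of $\sA^p$ at the torsion pair
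\[
(\sA^p\cap\sA^{p_c},\ \sA^p\cap\sA^{p_c}[-1]).
\]
An object of $\sA^p$ with $d$-dimensional support is concentrated in degree $p(d)$ at the $d$-dimensional points of its support, and its phase tends to $\psi_d-p(d)$. If it lies in the torsion class then $p_c(d)=p(d)$, so this limit is $>c$. If it lies in the torsion free class then $p_c(d)=p(d)-1$, so the limit is $<c$. The two classes are closed under quotients and subobjects respectively, so the claim follows.

Taking $c$ slightly above and slightly below $\phi(\infty)$ gives Lemma \ref{lem_cut}(a).
\end{proof}

\section{A family of Bridgeland stability conditions}\label{sec_family}

Let $R=\Lambda\otimes\bb R$, and let $\Stab(X)$ be the space of stability conditions $\sigma=(Z,\sP)$ with the support property on $\Lambda$. Norms on $R$ are Euclidean, and linear forms carry the operator norm. We write $\dist$ for the distance between slicings. The stability condition $e^{i\theta}\sigma$ is obtained by multiplying $Z$ by $e^{i\theta}$ and adding $\theta/\pi$ to all phases.

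\subsection{Deformations}
We use the following standard facts.
\begin{enumerate}[\rm(D1)]
\item The space $\Stab(X)$ is Hausdorff and $\sigma\mapsto Z$ is a local homeomorphism. Two stability conditions with the same $Z$ and with slicings at distance $<1$ are equal \cite[Theorem 1.2, Lemma 6.4]{Br}. In particular, paths of central charges have at most one lift with a given initial point. If all paths in a continuous family lift, with continuously varying initial points, then the lifts vary continuously.
\item Let $Q$ be a quadratic form that is nonnegative on $\sigma$-semistable objects. Suppose that $Q$ is negative definite on $\ker Z_s$ along a path $Z_s$ starting at $Z$. Then the path lifts, and $Q$ stays nonnegative on semistable objects along the lift \cite[Proposition A.5]{BMS}.
\item The mass and the extreme phases $\phi^\pm$ of an object are continuous, stability is open, and $\sP(\phi)$ has finite length. The subquotients of an object $E\in\sP(\phi)$ have finitely many classes. For $\sigma'$ close to $\sigma$, the Harder--Narasimhan (HN) factors of this $E$ for $\sigma'$ lie in $\sP(\phi)$ (cf.\ \cite[\S9]{Br2}).
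\end{enumerate}
For the last assertion, note that the $\sigma$-factors of the $\sigma'$-factors have bounded mass, hence finitely many classes, and that their phases tend to $\phi$ as $\sigma'\to\sigma$.

We call the Jordan--H\"older factors of $E_0\in\sP(0)$ the \emph{central factors} of $E$.

\begin{lem}\label{lem_const}
Let $\sigma_s$ be a path in $\Stab(X)$. Suppose that each central factor $F$ of $E$ at $s_0$ has $\Im Z_s(F)=0$ for $s$ near $s_0$. Then $E_+,E_0,E_-$ and the central factors are constant near $s_0$. In particular, the cut is constant along any path on which $\Im Z$ is constant.
\end{lem}

\begin{proof}
By (D3), near $s_0$ the objects $E_+$ and $E_-$ keep positive and negative phases, and each $F$ stays stable of phase $0$.
\end{proof}

\begin{lem}\label{lem_real}
Let $\sigma$ have central charge $A+iB$. Let $A'$ be a real linear form, and suppose there is $c>0$ with $A'(F)\ge c\|F\|$ for all semistable $F$ of phase in $(-c,c)$. Then the segment from $A+iB$ to $A'+iB$ lifts, with constant cut. If a quadratic form $Q$ is nonnegative on $\sigma$-semistable objects and nonpositive on the kernels along the segment, then it is nonnegative on the semistable objects at the end point.
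\end{lem}

\begin{proof}
By the support property, $Q_0=AA'+NB^2-\kappa\|\cdot\|^2$ is nonnegative on $\sigma$-semistable objects for small $\kappa>0$ and large $N$. On the kernel of $(1-s)A+sA'+iB$, with $0\le s\le1$, we have $B=0$ and $AA'\le0$. So $Q_0$ is negative definite there. Apply (D2) to $Q_0$, and then to $Q+\kappa'Q_0$ with $\kappa'\to0^+$.
\end{proof}

\begin{lem}\label{lem_ball}
Fix a norm on $R$ and $\sigma=(Z,\sP)\in\Stab(X)$.
\begin{enumerate}[\rm(a)]
\item Suppose $\|F\|\le|Z(F)|$ for all semistable $F$. Then the ball $\|Z'-Z\|\le\frac12$ lifts through $\sigma$. Its members $\sigma'$ satisfy $\|F\|\le2|Z'(F)|$ for $\sigma'$-semistable $F$, and $\dist(\sP,\sP')\le\|Z'-Z\|$.
\item If the ball $\|Z'-Z\|\le1$ lifts through $\sigma$, then $\|F\|\le|Z(F)|$ for all $\sigma$-semistable $F$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first two claims follow from (D2) for $|Z|^2-\|\cdot\|^2$. A change of the central charge of small norm $h$ then changes the value on each semistable object by a relative amount at most $2h<\sin\pi h$. By \cite[Theorem 7.1]{Br} it moves the slicing by at most $h$. Now subdivide the segment from $Z$ to $Z'$.

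(b) After a rotation, $F\in\sP(0)$. Choose a real linear form $\ell$ of norm 1 with $\ell(F)=\|F\|$. By Lemma \ref{lem_const}, $F$ stays semistable of phase $0$ along $Z-s\ell$ for $0\le s\le1$. Hence $Z(F)>\ell(F)$.
\end{proof}

\subsection{Slow stability conditions}
The ring $R$ is local, and its maximal ideal $\mathfrak m$ consists of the classes of rank 0. Since the Euler pairing is nondegenerate, the annihilator of $\mathfrak m$ is spanned by the class $\pt$ of a point. Therefore
\begin{equation}\label{eq_socle}
\pt\in wR\qquad\text{for every }0\ne w\in R.
\end{equation}

Choose globally generated vector bundles $V_j$, one of them $\sO_X$, whose classes span $R$. Let $\sO(1)$ be a very ample power of $\omega$ such that all $V_j^*(1)$ are globally generated. This gives exact sequences of bundles $0\to V_j\to\sO(1)^{N_j}\to V_j'\to0$. Let $\sV$ consist of $\sO(1)$, the $V_j$ and the $V_j'$. Write $T$ for the functor $-\otimes\sO(1)$ and for the class of $\sO(1)$. Put
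\[
y:=T-1,\qquad\sK:=\Big\{\sum_{V\in\sV}s_V([V]-\rk V):s_V>0\Big\}.
\]
Then $\sK$ is an open cone in $\mathfrak m$. Adding up the exact sequences shows that $y\in\sK$.

\begin{lem}\label{lem_pos}
There is $\eta_0\in(0,\frac14)$ such that the following hold for every slicing $\sP$ with $\dist(\sP,T\sP)<\eta_0$.
\begin{enumerate}[\rm(a)]
\item For $V\in\sV$ we have $V\otimes\sP(\phi)\subset\sP[\phi,\phi+\frac14]$ and $V^*\otimes\sP(\phi)\subset\sP[\phi-\frac14,\phi]$.
\item If $(Z,\sP)\in\Stab(X)$, and $\phi$ is the largest or the smallest phase of a skyscraper sheaf $\sO_\xi$, then $Z(\pt)\in\bb R\,e^{i\pi\phi}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A globally generated bundle $G$ has a left resolution whose $i$th term is a sum of copies of some $\sO(-t_i)$, with $t_0=0$ and $t_i\ge0$. As $\Ext^{n+1}$ vanishes between sheaves, $G$ is a direct summand of the part of the resolution in degrees $[-n,0]$. If $\eta_0t_i\le1$ for $i\le n$, then each $\sO(-t_i)[i]\otimes-$ preserves $\sP(\ge\phi)$, and so does $G\otimes-$. By adjunction, $G^*\otimes-$ preserves $\sP(\le\phi)$. Apply this to $G=V$ and to $G=V^*(k)$ for a fixed large $k$, and require also $k\eta_0\le\frac14$.

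(b) Let $F\to\sO_\xi\to G$ be the triangle in which $F$ is the first HN factor, of phase $\phi$. For $V\in\sV$, the object $F\otimes V$ is an extension of $\sO_\xi^{\rk V}$ by $G\otimes V[-1]$, so it lies in $\sP(\le\phi)$. By (a) it lies in $\sP(\phi)$. Thus $\Im(e^{-i\pi\phi}Z)$ vanishes on $[F]R$, which contains $\pt$. For the last HN factor use $V^*$ in the same way.
\end{proof}

For a linear form $Z$ on $R$ and $x\in R$, let $Z\cdot x$ denote the form $w\mapsto Z(xw)$.

\begin{defn}
Let $0<\eta<\eta_0$. A stability condition $\sigma=(Z,\sP)$ is \emph{$\eta$-slow} if, for some norm on $R$,
\begin{enumerate}[\rm(i)]
\item $\|F\|\le|Z(F)|$ for all semistable $F$;
\item $\|yw\|\le\eta\|w\|$ and $|Z(yw)|\le\eta\|w\|$ for all $w\in R$;
\item the lift of $Z\cdot T$ given by Lemma \ref{lem_ball}{\rm(a)} is $(Z\cdot T,T^{-1}\sP)$.
\end{enumerate}
It is \emph{normalized} if all skyscraper sheaves are semistable of phase $\frac12$.
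\end{defn}

An $\eta$-slow stability condition has $\dist(\sP,T\sP)\le\eta$. In a connected continuous family satisfying (i) and (ii), condition (iii) holds everywhere once it holds at one point, because it asserts the equality of two continuous lifts of the same map.

\begin{prop}\label{prop_slow}
For every $\eta\in(0,\eta_0)$ there is a normalized $\eta$-slow stability condition whose central charge depends only on the Hilbert polynomial.
\end{prop}

\begin{proof}
Let $\iota\colon X\hookrightarrow\bb P^N$ be given by $\sO(1)$. Let $C$ be an elliptic curve and $H=H_1+\dots+H_N$ the product polarization of $C^N$. Let $\varpi\colon C^N\to\bb P^N$ be the quotient by $(\bb Z/2)^N\rtimes S_N$, so that $\varpi^*\sO(1)=\sO(2H)$. Let $\Gamma$ be the quotient of $K(C^N)$ recording the numbers $H_{j_1}\cdots H_{j_s}\Ch_{N-s}$.

We use the following results from \cite[\S5, Theorems 6.3 and 6.5]{Li} and \cite[Theorem 6.2]{LLL}. The first rests on work of Liu, of Fu--Li--Zhao, and of Li--Macr\`i--Perry--Stellari--Zhao.
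\begin{itemize}
\item For any stability condition on $C^N$ with respect to $\Gamma$, skyscraper sheaves are stable of a common phase. For $z\in\bb Q+i\bb Q_{>0}$ there is exactly one, $(Z_z,\sP_z)$, for which this phase is 1 and $Z_z=-\int e^{-zH}\Ch$.
\item We have $\sP_z\otimes\sO(H)=\sP_{z+1}$. If $[k]$ is multiplication by $k$, then $[k]_*\sP_{k^2z}(\phi)\subset\sP_z(\phi)$ and $Z_{k^2z}=Z_z\circ[k]_*$.
\item For $\Im z\gg0$, the preimages of the $\sP_z(\phi)$ under $\varpi^*\iota_*$ form a slicing of $D^b(X)$, with central charge $Z_z\circ\varpi^*\iota_*$.
\end{itemize}

Let $(Z,\sP)$ be this last pair for $z=k^2i$ with $k\gg0$. Then $Z$ depends only on the Hilbert polynomial, and skyscraper sheaves lie in $\sP(1)$. The functor $\Psi=[k]_*\varpi^*\iota_*$ kills no nonzero object. It sends $\sP$ to $\sP_i$ and $T\sP$ to $\sP_{i+2/k^2}$. By the deformation theorem and the uniqueness above,
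\begin{equation}\label{eq_close}
\dist(\sP,T\sP)\le\dist(\sP_i,\sP_{i+2/k^2})\longrightarrow0\qquad(k\to\infty).
\end{equation}

Fix a Euclidean norm on $\Gamma_{\bb R}$ that is at most $|Z_i|$ on $\sP_i$-semistable objects. Define a seminorm on $R$ by $|w|=\|\Psi w\|$. On classes, $\Psi$ intertwines $T$ with $e^{2H/k^2}$. So, with constants independent of $k$,
\[
|yw|=O(k^{-2})|w|,\qquad|Z(w)|=O(|w|),\qquad|F|\le|Z(F)|\ \text{ for semistable }F.
\]
Let $F\in\sP(\phi)$. By Lemma \ref{lem_pos}(a), both $F\otimes V_j$ and $F\otimes V_j'$ lie in $\sP[\phi,\phi+\frac14]$. The sum of their masses is therefore at most $\sqrt2N_j|Z(F(1))|=O(|Z(F)|)$. Hence $|F\otimes V|=O(|Z(F)|)$ for all $V\in\sV$.

Put $\|w\|^2=c^2\sum_{V\in\sV}|wV|^2$. This is a norm by \eqref{eq_socle}. For a small $c>0$ independent of $k$ it satisfies (i). In particular $(Z,\sP)\in\Stab(X)$; on the full support property see also \cite{Ch}. For large $k$ it satisfies (ii), and (iii) follows from \eqref{eq_close} and (D1). Finally, rotate by $e^{-i\pi/2}$.
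\end{proof}

\subsection{Multiplying the central charge}
Let $\sU\subset\Stab(X)$ be the open set where $\dist(\sP,T\sP)<\eta_0$ and $\Im Z(\pt)>0$. In the next Proposition the loss of slowness does not depend on $\lambda$, which is what allows us to iterate it.

\begin{prop}\label{prop_mult}
Fix $x\in\sK$. There are continuous maps $\sigma\mapsto\sigma^x$ on $\sU$ and $(\sigma,\lambda)\mapsto\sigma_\lambda$ on $\sU\times\bb R$, with values in $\Stab(X)$, such that the following hold when $\sigma$ has central charge $Z=A+iB$.
\begin{enumerate}[\rm(a)]
\item The central charges of $\sigma^x$ and $\sigma_\lambda$ are $B\cdot x+iB$ and $Z\cdot(1+\lambda x)$, and $\sigma_0=\sigma$.
\item The cuts of $\sigma_\lambda$ and $e^{i\arctan\lambda}\sigma^x$ are equal.
\item If $\sigma$ is normalized and $\eta$-slow with $3\eta<\eta_0$, then $\sigma_\lambda$ is normalized and $2\eta$-slow.
\end{enumerate}
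\end{prop}

\begin{proof}
Write $x=\sum s_V([V]-\rk V)$ and $B^\phi=\Im(e^{-i\pi\phi}Z)$. For $F\in\sP(\phi)$, Lemma \ref{lem_pos}(a) gives
\begin{equation}\label{eq_pos}
B^\phi(xF)=\sum_Vs_V\,|B^\phi(F\otimes V)|.
\end{equation}
By \eqref{eq_socle} and $B(\pt)\ne0$, the function $\sum s_V|B(wV)|$ is bounded below by a positive multiple of $\|w\|$. Hence $B(xF)\ge c\|F\|$ for some $c>0$ when $|\phi|$ is small. Lemma \ref{lem_real} now gives $\sigma^x$, with the same cut as $\sigma$.

The quadratic form
\[
Q_A(w):=\Im\big(\overline{Z(w)}\,Z(xw)\big)=A(w)B(xw)-B(w)A(xw)
\]
is nonnegative on $\sigma$-semistable objects by \eqref{eq_pos}. It is nonpositive on the kernels along the segment. So it is nonnegative on $\sigma^x$-semistable objects.

Now replace $A$ by any $A'$ with $\|A'-A\|\le c'$, for a small $c'>0$. The deformed stability condition lies in $\sU$ and has the same cut, by Lemma \ref{lem_const}. It gives the same $\sigma^x$, since a stability condition is determined by its cut and central charge. Hence all the forms $Q_{A'}$ are nonnegative on $\sigma^x$-semistable objects.

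Let $F$ be semistable of phase 0 for $e^{i\arctan\lambda}\sigma^x$. Then $B(xF)>0$ and $B(F)=-\lambda B(xF)$, so
\[
0\le Q_{A'}(F)=B(xF)\,A'\big((1+\lambda x)F\big).
\]
Varying $A'$ gives $A((1+\lambda x)F)\ge c'\|(1+\lambda x)F\|$. This holds for every $\lambda$, and $1+\lambda x$ is a unit. So Lemma \ref{lem_real} applies to $\sqrt{1+\lambda^2}\,e^{i\arctan\lambda}\sigma^x$, whose central charge has imaginary part $B\cdot(1+\lambda x)$, with the new real part $A\cdot(1+\lambda x)$. We define $\sigma_\lambda$ to be the result. Both $\sigma^x$ and $\sigma_\lambda$ are end points of lifts of paths that depend continuously on $(\sigma,\lambda)$, so they are continuous by (D1). This proves (a) and (b).

For (c), use the norm for which $\sigma$ is slow. By Lemma \ref{lem_ball}(a), the ball of radius $\frac12$ about $Z$ lifts. Its members $\sigma'$ are $3\eta$-slow for the norm $\frac12\|\cdot\|$, and they satisfy $\Im Z'(\pt)\ge|Z(\pt)|-\frac12\|\pt\|>0$. So they lie in $\sU$. Their images $\sigma'_\lambda$ form a lift of the unit ball about $Z\cdot(1+\lambda x)$ for the norm
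\[
\|w\|_\lambda:=\tfrac12\|(1+\lambda x)w\|.
\]
By Lemma \ref{lem_ball}(b), $\sigma_\lambda$ satisfies (i) for this norm. It satisfies (ii) with $2\eta$ because $R$ is commutative, and (iii) follows by continuity in $\lambda$. Finally $x\cdot\pt=0$, so Lemma \ref{lem_pos}(b) puts the extreme phases of skyscraper sheaves in $\frac12+\bb Z$ for all $\lambda$. By continuity they equal $\frac12$.
\end{proof}

\subsection{The family}\label{sec_thefamily}
The set $(1+\sK)(1-\sK)$ is open in $1+\mathfrak m$. It contains $1$, because $(1-\kappa y)^{-1}\in1+\sK$ for small $\kappa>0$. Every element of $1+\mathfrak m$ is a power of an element close to 1. It is therefore a finite product of factors $1\pm x$ with $x\in\sK$.

Write $\Ch^{-1}(U/\td X)$ as such a product. Start from Proposition \ref{prop_slow} with a small enough constant, and apply Proposition \ref{prop_mult} once for each factor. We obtain a normalized $\eta$-slow $\sigma^\circ$, with $3\cdot2^n\eta<\eta_0$, whose central charge $Z^\circ(w)$ depends only on $\chi_w$.

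For $f\in\bb R[y]$ put $\lra{f,w}:=\Im Z^\circ(fw)$. On the polynomials $\chi_w$, the element $y$ acts as a difference operator. So $\lra{y^d,\cdot}$ is a linear form on $\bb R[t]_{\le n}$ that vanishes in degrees $<d$ and is positive on $t^d$. We use this to identify $\bb R[y]_{\le n}$ with the dual of $\bb R[t]_{\le n}$.

Apply Proposition \ref{prop_mult} $n$ more times with $x=y$. We get normalized slow stability conditions $\sigma(\lambda)$, continuous in $\lambda\in\bb R^n$, with central charges $Z^\circ\cdot\prod_j(1+\lambda_jy)$. By (D1) the order of the $n$ operations is irrelevant, and $\sigma(\lambda)$ is symmetric in the $\lambda_j$. Set $\lambda_j=\tan\theta_j$ and
\[
\Theta^\circ:=(-\tfrac\pi2,\tfrac\pi2)^n\subset\Theta:=\bb R\times(-\tfrac\pi2,\tfrac\pi2)^{n-1},\qquad
\Phi_j:=\cos\theta_j+y\sin\theta_j,\qquad B_\theta:=\prod_j\Phi_j.
\]
For $\theta\in\Theta^\circ$, let $\tau_j(\theta)$ be $e^{i\theta_j}\sigma(\lambda|_{\lambda_j=0})^y$ with its central charge multiplied by $\prod_{l\ne j}\cos\theta_l$. Writing $\partial_j=\partial/\partial\theta_j$, this central charge is
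\begin{equation}\label{eq_charge}
e^{i\theta_j}(y+i)\prod_{l\ne j}\Phi_l=\partial_jB_\theta+iB_\theta.
\end{equation}
Changing $\theta_j$ only rotates $\tau_j$. By Proposition \ref{prop_mult}(b), all the $\tau_j(\theta)$ have the same cut as $\sigma(\lambda)$.

We extend $\tau_1$ by rotation to a continuous map
\[
\tau\colon\Theta\to\Stab(X),
\]
with slicings $\sP_\theta$. Adding $\pi$ to $\theta_1$ adds 1 to all phases. Suppose that $\theta\le\theta'$ in every coordinate, and that $\theta_1$ or $\theta_1'$ is not in $\frac\pi2+\pi\bb Z$. Changing one coordinate at a time gives
\begin{equation}\label{eq_mono}
\sP_\theta(>0)\subset\sP_{\theta'}(>0),\qquad\sP_{\theta'}(<0)\subset\sP_\theta(<0).
\end{equation}

\begin{prop}\label{prop_bound}
For each $E\in D^b(X)$ there is a constant $C$ such that
\[
0\le\lra{\partial_jB_\theta,F}\le C\qquad(1\le j\le n)
\]
for all $\theta\in\Theta$ and all central factors $F$ of $E$ with respect to $\tau(\theta)$. For each $v\in\Lambda$, a single constant works for all $\theta$ and all $E\in\sP_\theta(0)$ of class $v$.
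\end{prop}

\begin{proof}
For $\theta\in\Theta^\circ$ put $\ell(\theta)=\sum_i\lra{B_\theta,H^i(E)}$, where cohomology is taken in the heart $\sP_\theta(0,1]$. For every $j$, this equals $\sum|\lra{B_\theta,G}|$ summed over the $\tau_j(\theta)$-HN factors $G$ of $E$. These factors do not depend on $\theta_j$, and neither does the mass $M_j(\theta)$ of $E$ for $\tau_j(\theta)$. Hence
\[
\ell(\theta)\le M_j(\theta)\le\ell(\theta|_{\theta_j=\pi/4})+\ell(\theta|_{\theta_j=-\pi/4}).
\]
Iterating, every $M_j$ is bounded by $C_0:=\sum_{\theta\in\{\pm\pi/4\}^n}\ell(\theta)$. Now $E_0$ is an HN factor of phase 0 for each $\tau_j(\theta)$. So \eqref{eq_charge} gives $0<\lra{\partial_jB_\theta,F}\le\lra{\partial_jB_\theta,E_0}\le C_0$. For $j=1$ this holds on all of $\Theta$.

After a shift, only the case $\theta_1=\frac\pi2$, $j\ge2$ remains. Let $G$ be a nonzero object of $\sP_\theta(0)$ and let $h$ be small. Let $\theta^{G,h}$ be obtained by adding $h$ to $\theta_j$ and adjusting $\theta_1$ so that $B$ still vanishes on $G$. Its first coordinate is
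\[
\frac\pi2-h\,\frac{\lra{\partial_jB_\theta,G}}{\lra{\partial_1B_\theta,G}}+O(h^2),
\]
so it lies in $\Theta^\circ$ if $h\lra{\partial_jB_\theta,G}>0$. Suppose that $G$ is stable and $\lra{\partial_jB_\theta,G}<0$. For small $h<0$ it is stable of phase 0 at $\theta^{G,h}\in\Theta^\circ$, and letting $h\to0$ contradicts the previous paragraph. Thus $\partial_jB_\theta\ge0$ on $\sP_\theta(0)$.

Next take $h>0$ small. By (D3), $E_0$ has a filtration in $\sP_\theta(0)$ whose factors $G$ are HN factors of $E$ after $h$ is added to $\theta_j$. Their classes lie in a finite set independent of $h$. If $\lra{\partial_jB_\theta,G}>0$, then $G$ is the phase 0 factor of $E$ at $\theta^{G,h}\in\Theta^\circ$. So in all cases $\lra{\partial_jB_\theta,G}\le C_0+1$ for small $h$. Each central factor of $E$ is a Jordan--H\"older factor of some $G$, which proves the first assertion.

If $E\in\sP_\theta(0)$ has class $v$, nonnegativity gives $\lra{\partial_jB_\theta,F}\le\lra{\partial_jB_\theta,v}$, and this is bounded in $\theta$.
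\end{proof}

\section{Limits along paths}\label{sec_limits}

In this Section we fix a datum $(\varphi,L)$ and attach to it a path $\theta(m)$ in $\Theta$. Asymptotic notation refers to $m\to\infty$, and $a\lesssim b$ means $a=O(b)$.

\subsection{The path of a datum}
Put $b_d(w)=\lra{y^d,w}$. Under the identification of \S\ref{sec_thefamily}, for $d\ge0$ we have
\[
L_d=s_dy^d+(\text{higher powers of }y),\qquad s_d=a_d\sin\pi\varphi_d,\quad a_d>0.
\]
For $M>0$, let $\gamma(M)$ be the minimum of 1 and all the nonzero numbers $|L_d(\chi_w)|$, where $|d|\le n$ and $w\in\Lambda$ satisfies $|b_e(w)|\le M$ for all $e\ge\max(d,0)$. The $\chi_w$ have rational coefficients with bounded denominators. So there are finitely many such numbers, and $\gamma$ is positive and nonincreasing. Choose a continuous function $g$ on $(0,1)$ with
\begin{equation}\label{eq_g}
0<g(\eps)\le\min\big(\eps^{4n+4},\ \gamma(1/\eps)^8\big).
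\end{equation}
For real $m>1$ define
\[
\eps_{n+1}=\frac1m,\quad\eps_d=g(\eps_{d+1}),\qquad c_n=1,\quad c_{d-1}=\eps_dc_d,\qquad f_m=\sum_{d=-n}^nc_dL_d\in\bb R[y]_{\le n}.
\]
For fixed $w$ and $m\gg0$, the number $\lra{f_m,w}$ has the sign of $L(w)$.

\begin{lem}\label{lem_roots}
For $m\gg0$, the polynomial $f_m$ has $n$ distinct roots $-u_1,\dots,-u_n$ in $\bb R\cup\{\infty\}$, and
\begin{enumerate}[\rm(a)]
\item $u_j\sim(s_{j-1}/s_j)\,\eps_j$ if neither $j-1$ nor $j$ is resonant;
\item $u_d\sim-u_{d+1}\sim(-s_{d-1}\eps_d\eps_{d+1}/s_{d+1})^{1/2}$ if $d$ is resonant and $0<d<n$;
\item $u_1=O(\eps_0\eps_1)$ if $0$ is resonant, and $1/u_n=O(1)$ if $n$ is resonant.
\end{enumerate}
\end{lem}

\begin{proof}
The coefficient of $y^d$ in $f_m$ is $s_dc_d+O(c_{d-1})$. Let $a<b$ be consecutive nonresonant indices, so that $b-a\le2$. Put $\varrho=(c_a/c_b)^{1/(b-a)}$, which lies between $\eps_{a+1}$ and $\eps_b$. Since $\eps_d/\eps_{d+1}\to0$ for all $d$, we have
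\[
f_m(\varrho z)/(c_a\varrho^a)\longrightarrow s_az^a+s_bz^b
\]
coefficientwise. If $b=a+2$ then $s_as_b<0$, because $\varphi_{a+1}\in\bb Z$. So the limit always has $b-a$ simple nonzero real roots. This gives (a) and (b).

If $0$ is resonant, then $f_m(\eps_0\eps_1z)/c_{-1}=\beta+s_1z+o(1)$, where $\beta$ is independent of $z$ and bounded in $m$. If $n$ is resonant, then $z^nf_m(1/z)/c_{n-1}=\beta+s_{n-1}z+o(1)$ with another such $\beta$. In both cases there is a bounded real root $z$, which gives (c). The $n$ roots found differ in order of magnitude or in sign.
\end{proof}

Define $\theta(m)\in\Theta$ by $\cot\theta_j=u_j$. This leaves $\theta_1$ undetermined modulo $\pi$. We require that $\frac12+\frac{\theta_1}\pi$ have integer part $\lfloor\varphi_0\rfloor$ if $\varphi_0\notin\bb Z$, and that it tend to $\varphi_0$ if $\varphi_0\in\bb Z$. Then $\theta(m)$ is continuous for $m\gg0$, and $B_{\theta(m)}$ is a multiple of $f_m$. The multiple is positive, as one sees from the constant terms when $\varphi_0\notin\bb Z$ and from the linear terms when $\varphi_0\in\bb Z$. Lemma \ref{lem_roots} also gives
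\begin{equation}\label{eq_sep}
|\cos\theta_j|\lesssim|\sin(\theta_l-\theta_j)|\quad(l\ne j),\qquad
(\eps_{j-1}\eps_j)^{1/2}\lesssim\cos\theta_j\quad(j\ge2).
\end{equation}
Replacing the datum by $(\varphi+1,-L)$ adds $\pi$ to $\theta_1$ and shifts all the categories involved by $[-1]$.

\subsection{Absence of walls}

\begin{lem}\label{lem_num}
For each $C$ there is $m_0$ with the following property. If $m\ge m_0$, and $w\in\Lambda$ satisfies $\lra{B_\theta,w}=0$ and $|\lra{\partial_jB_\theta,w}|\le C$ for all $j$ at $\theta=\theta(m)$, then $L(w)=0$.
\end{lem}

\begin{proof}
All implied constants are independent of $w$. Put $\Psi_j=\prod_{l\ne j}\Phi_l$. By \eqref{eq_charge}, both $|\lra{\Psi_j,w}|$ and $|\lra{y\Psi_j,w}|$ are at most $C$. For $1\le k\le n$, Lagrange interpolation of $y^{k-1}$ at the roots of $\Phi_1,\dots,\Phi_k$ gives
\begin{equation}\label{eq_lag}
y^{k-1}\prod_{l>k}\Phi_l=\sum_{j\le k}\Big(\prod_{l\le k,\ l\ne j}\frac{\cos\theta_j}{\sin(\theta_l-\theta_j)}\Big)\Psi_j.
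\end{equation}
The coefficients on the right are bounded, by \eqref{eq_sep}.

Let $M_d$ be the maximum of 1 and the $|b_e(w)|$ with $e\ge\max(d,0)$. We claim that
\begin{equation}\label{eq_M}
M_d\lesssim\eps_{d+1}^{-3/4}\qquad(|d|\le n).
\end{equation}
Equation \eqref{eq_lag} for $k=n$, and its product with $y$, show that $M_{n-1}$ is bounded. For $1\le k<n$, the left side of \eqref{eq_lag} has bounded coefficients, and its lowest coefficient is $\prod_{l>k}\cos\theta_l\gtrsim\eps_k^{1/2}\eps_{k+1}^n$. By descending induction and \eqref{eq_g},
\[
M_{k-1}\lesssim\eps_k^{-1/2}\eps_{k+1}^{-n}M_k\lesssim\eps_k^{-1/2}\eps_{k+1}^{-n-1}\le\eps_k^{-3/4}.
\]
For $d<0$ we have $M_d=M_0$. This proves \eqref{eq_M}.

Suppose $L(w)\ne0$, and let $d$ be the largest index with $L_d(\chi_w)\ne0$. For large $m$ we have $M_d\le1/\eps_{d+1}$, so $|L_d(\chi_w)|\ge\gamma(1/\eps_{d+1})\ge\eps_d^{1/8}$. On the other hand, $\lra{f_m,w}=0$ gives
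\[
|L_d(\chi_w)|\le\sum_{e<d}\frac{c_e}{c_d}|L_e(\chi_w)|\lesssim\sum_{e<d}\eps_{e+1}M_e\lesssim\eps_d^{1/4}.
\]
These bounds are incompatible for large $m$.
\end{proof}

Let $\sD_+$, $\sD_0$ and $\sD_-$ consist of the objects that lie, for all $m\gg0$, in $\sP_{\theta(m)}(>0)$, $\sP_{\theta(m)}(0)$ and $\sP_{\theta(m)}(<0)$ respectively.

\begin{prop}\label{prop_limit}
The triple $(\sD_+,\sD_0,\sD_-)$ is a cut satisfying Lemma \ref{lem_cut}{\rm(b)}. For each $v\in\Lambda$ there is $m_0$ such that, for every $m\ge m_0$, the categories $\sP_{\theta(m)}(0)$ and $\sD_0$ contain the same objects of class $v$. The Jordan--H\"older factors of these objects do not depend on $m\ge m_0$.
\end{prop}

\begin{proof}
Fix $E$. By Proposition \ref{prop_bound} and Lemma \ref{lem_num}, for $m\gg0$ every central factor $F$ of $E$ has $L(F)=0$. So $B_{\theta(m')}$ vanishes on $F$ for all $m'$. By Lemma \ref{lem_const}, the factors $E_+,E_0,E_-$ are locally constant on a half line, hence constant there. This gives the required filtration. The other properties of a cut pass to the limit. Condition (b) holds because $\lra{B_{\theta(m)},w}$ eventually has the sign of $L(w)$.

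For semistable objects of class $v$ and phase 0, the constant in Proposition \ref{prop_bound} depends only on $v$. Let $m_0$ be the corresponding number from Lemma \ref{lem_num}. For $E$ of class $v$, the set of $m\ge m_0$ with $E\in\sP_{\theta(m)}(0)$ is closed by (D3). By Lemma \ref{lem_const} it is open, and the Jordan--H\"older factors are locally constant on it. So it is either empty or the whole half line.
\end{proof}

\subsection{The limit cut}
We begin with data that have no resonant index. The second half of the following proof is a form of the description of t-structures by supports \cite{AJS}.

\begin{prop}\label{prop_perv}
If no index is resonant, then $\sD_+=D^{p,\le0}$ and $\sD_-=D^{p,\ge1}$, where $p(d)=\lfloor\varphi_d\rfloor$.
\end{prop}

\begin{proof}
After a shift, $p(0)=0$ and $\theta(m)\in\Theta^\circ$. If $\chi_w$ has degree $d$, then $L(w)$ has the sign of $(-1)^{p(d)}$ times the leading coefficient of $\chi_w$. In particular $\sD_0=0$. So $(\sD_+,\sD_-)$ is a t-structure, with heart $\sA=\sD_+\cap\sD_-[1]$, and $L\succ0$ on the nonzero objects of $\sA$. The cuts along the path belong to normalized slow stability conditions. Hence $\sA$ contains the skyscraper sheaves, and Lemma \ref{lem_pos}(a) gives $\sD_+[1]\subset T\sD_+\subset\sD_+$.

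We claim that $T\sD_+=\sD_+$. For $E\in\sD_+$, take the triangle $E'\to E\to K$ with $E'\in T\sD_+$ and $K\in T\sD_-$. Then $K\in\sD_+\cap T\sD_-$, so both $K$ and $T^{-1}K[1]$ lie in $\sA$. Their polynomials have opposite leading terms, so $K=0$.

It follows that $R\mathcal Hom(E,F)\in D^{\ge1}(X)$ for $E\in\sD_+$ and $F\in\sD_-$. Hence, for every point $\xi$,
\begin{equation}\label{eq_local}
\Ext^{\le0}(E_\xi,F_\xi)=0,\qquad\dep_\xi F-\tp_\xi E=\dep_\xi R\mathcal Hom(E,F)\ge1.
\end{equation}
We show by induction on $d=\dim\xi$ that $\tp_\xi E\le p(d)<\dep_\xi F$ for all such $E$ and $F$. For $d=0$, apply \eqref{eq_local} with $\sO_\xi\in\sD_+$ and with $\sO_\xi[-1]\in\sD_-$.

Let $d>0$ and $k=p(d-1)$. Specializing $\xi$ to a point of dimension $d-1$ gives $\tp_\xi E\le k\le\dep_\xi F$, by semicontinuity. Together with \eqref{eq_local}, this gives an $h\in\{k-1,k\}$ with $\tp_\xi E\le h<\dep_\xi F$ for all $E$ and $F$. Since $p(d)\in\{k-1,k\}$, it suffices to prove that $h\equiv p(d)\pmod2$.

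Let $Y$ be the closure of $\xi$ and $G=\sO_Y[-h]$. Take the truncation triangles
\[
E\to G\to F,\qquad E'\to E\to K,
\]
with $E\in\sD_+$, $F\in\sD_-$, $E'\in\sD_+[1]$ and $K\in\sA$. Let $\zeta$ be either $\xi$ or a point outside $Y$. The map $G_\zeta\to F_\zeta$ vanishes, because $\dep_\xi F>h$. So $F_\zeta[-1]$ is a summand of $E_\zeta$, and \eqref{eq_local} forces $F_\zeta=0$. Next, $E'_\zeta\to E_\zeta=G_\zeta$ vanishes, because $\tp_\xi E'<h$. So $E'_\zeta[1]$ is a summand of $K_\zeta$, and \eqref{eq_local} forces $E'_\zeta=0$.

Thus $K$ is supported on $Y$, and $K_\xi=k(\xi)[-h]$. The polynomial $\chi_K$ has degree $d$ and leading coefficient of sign $(-1)^h$. Now $L(K)\succ0$ gives the congruence.

We have shown $\sD_+\subset D^{p,\le0}$ and $\sD_-\subset D^{p,\ge1}$. Both pairs are t-structures, so the inclusions are equalities.
\end{proof}

For a general datum, fix a small $\kappa>0$. Define two data without resonant indices by
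\[
\varphi_d^\pm=\varphi_d\pm\kappa,\qquad L_d^\pm=s_d^\pm y^d,\qquad s_d^\pm=a_d\sin\pi\varphi_d^\pm,
\]
and $L_d^\pm=0$ for $d<0$. Their perversities are $p^\pm$. From now on we take $g$ satisfying \eqref{eq_g} for all three data, and we let $\theta^\pm(m)$ be the two new paths.

\begin{prop}\label{prop_sandwich}
The cut $(\sD_+,\sD_0,\sD_-)$ satisfies Lemma \ref{lem_cut}{\rm(a)}.
\end{prop}

\begin{proof}
After a shift, $0<\varphi_0\le1$, so that $\theta^-(m)\in\Theta^\circ$. We compare the three paths for $m\gg0$, using Lemma \ref{lem_roots}.

If neither $j-1$ nor $j$ is resonant, then $\tan\theta_j\sim s_j/(s_{j-1}\eps_j)$. The ratio $\sin\pi(\varphi_j+\kappa)/\sin\pi(\varphi_{j-1}+\kappa)$ has positive derivative in $\kappa$, because $\sin\pi(\varphi_{j-1}-\varphi_j)>0$. So $\theta_j^-<\theta_j<\theta_j^+$.

If $d$ is resonant and $0<d<n$, then up to positive constants the pairs $(\tan\theta_d,\tan\theta_{d+1})$ for $\theta^-$, $\theta$ and $\theta^+$ are asymptotic to
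\[
(-\eps_d^{-1},\eps_{d+1}^{-1}),\qquad(\eps_d\eps_{d+1})^{-1/2}(1,-1),\qquad(\eps_d^{-1},-\eps_{d+1}^{-1}).
\]
So $\theta_{d+1}^-<\theta_d<\theta_d^+$ and $\theta_d^-<\theta_{d+1}<\theta_{d+1}^+$.

If $n$ is resonant, then $\tan\theta_n$ is bounded while $\tan\theta_n^\pm\to\pm\infty$. If $0$ is resonant, then $\theta_1-\frac\pi2=O(\eps_0\eps_1)$ while $\pm(\theta_1^\pm-\frac\pi2)\gtrsim\eps_1$.

Thus $\theta^-\le\theta\le\theta^+$ after a permutation of the coordinates of $\theta^-$, which does not change its cut. The claim follows from \eqref{eq_mono} and Proposition \ref{prop_perv}.
\end{proof}

Lemma \ref{lem_cut} and Propositions \ref{prop_limit} and \ref{prop_sandwich} now give

\begin{thm}\label{thm_lex}
Let $(\varphi,L)$ be a datum and $v\in\Lambda$. There is $m_0$ such that, for each $m\ge m_0$, an object of class $v$ is $\tau(\theta(m))$-(semi)stable of phase $0$ if and only if it is $L$-(semi)stable.\qed
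\end{thm}

\section{Equivalences of moduli spaces}\label{sec_moduli}

\subsection{The main theorems}
For $\sigma\in\Stab(X)$, let $\sM^\sigma(X,v)$ be the stack of families of $\sigma$-semistable objects of class $v$ and phase 0. Over a scheme $S$ of finite type, a family is a perfect complex on $X\times S$ whose derived fibers over closed points are such objects. Let $\sM^\sigma_{\sO_X}(X,v)$ be the stack of families with a trivialization of the determinant.

\begin{thm}\label{thm_pairs}
Let $X$ be a nonsingular complex projective variety of dimension $n$. Let $\alpha$ be the class of a $d$-dimensional sheaf, and $v=[\sO_X]-\alpha$.
\begin{enumerate}[\rm(a)]
\item If $d\le n-2$ and $-1\le q\le n-3$, there is $\sigma\in\Stab(X)$ such that
\[
P_q(X,\alpha)\cong\sM^\sigma_{\sO_X}(X,v),
\]
and all objects on the right are $\sigma$-stable. This applies in particular to Le Potier's moduli space of limit stable pairs.
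\item If $d\le n-3$, then for every parameter $\delta$ there is $\sigma\in\Stab(X)$ such that
\[
P^\delta(X,\alpha)\cong\sM^\sigma_{\sO_X}(X,v),
\]
and $\delta$-stable pairs correspond to $\sigma$-stable objects.
\end{enumerate}
Both isomorphisms send $(F,s)$ to $[\sO_X\xrightarrow{s}F]$.
\end{thm}

\begin{proof}
If $\deg\delta\ge d$, then (b) is a case of (a). Otherwise, and for (a), take the datum of Proposition \ref{prop_pairs} and the stability condition given by Theorem \ref{thm_lex}. The two sides then have the same objects over $\bb C$. They are defined inside the two groupoids of Proposition \ref{prop_family} by conditions on closed fibers, so that Proposition identifies them.
\end{proof}

Fixing the Chern character in cohomology selects corresponding open and closed substacks. For $n=4$, $d=2$ and $q=1$, the moduli space $P(X,\Ch)$ of \cite{GJL} is therefore a Bridgeland moduli space. All the stability conditions in Theorem \ref{thm_pairs} belong to the connected family $\tau(\Theta)$. So the Hilbert scheme and the spaces of pairs in the Theorem are related by Bridgeland wall-crossing.

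Proposition \ref{prop_poly} and Theorem \ref{thm_lex} give the statement in arbitrary rank.

\begin{thm}\label{thm_poly}
Consider a polynomial stability condition \eqref{eq_bayer}, with any stability vector $\rho$ and associated perversity, any polarization $\omega$, and any rational $U$. Let $v\in\Lambda$ with $Z^{\rm pol}(v)\ne0$, and let $\phi$ be a phase function of $Z^{\rm pol}(v)$. Then there is $\sigma\in\Stab(X)$ such that an object of class $v$ is polynomial (semi)stable of phase $\phi$ if and only if it is $\sigma$-(semi)stable of phase $0$. In particular, the moduli stack of these objects is $\sM^\sigma(X,v)$.\qed
\end{thm}

\subsection{Examples in codimensions 1 and 2}\label{sec_examples}
We show that the bounds on $d$ in Theorem \ref{thm_pairs} cannot be raised, even if polynomial stability conditions are allowed. Let $X=\bb P^n$ with $n\ge3$, and let $\sO(1)=\omega$ now denote the hyperplane bundle.

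\smallskip\noindent\textbf{Codimension 1.}
For a hyperplane $H$, the pair $\sO_X\to\sO_H$ is limit stable, and it is $\delta$-stable for every $\delta$. Its complex is $\sO(-1)$ for every $H$. So the map from pairs to complexes is not injective.

\smallskip\noindent\textbf{Codimension 2.}
Let $Y\ne Y'$ be linear subspaces of codimension 2. Put $G=\sO_{Y'}(1)$ and $\delta=\chi_G-\chi_{\sO_Y}$. The pair $(\sO_Y\oplus G,(1,0))$ is $\delta$-semistable, since both nontrivial saturated subsheaves give equality in \eqref{eq_delta}. Its complex is $I_Y\oplus G[-1]$. If this complex is semistable for some slicing, then both summands are semistable of the same phase. Hence so is every extension
\[
I_Y\to E\to G[-1],
\]
and $E$ has the same class and trivial determinant.

We have $\Ext^2(G,\sO(k))=H^0(\sO_{Y'}(k+1))$. Choose a linear form vanishing on $Y$ but not on $Y'$, and view it as a map $\sO(-1)\to I_Y$. It sends a generator of $\Ext^2(G,\sO(-1))$ to a class in $\Ext^2(G,I_Y)$ whose image in $\Ext^2(G,\sO_X)$ is nonzero. For the corresponding $E$, no nonzero map $H^0(E)=I_Y\to\sO_X$ extends to $E$. So $E$ is not the complex of a pair. Therefore no Bridgeland or polynomial stability condition has the $\delta$-semistable pairs as its only semistable objects of this class, phase and determinant.

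\begin{thebibliography}{99}

\bibitem{AJS} L.~Alonso Tarr\'io, A.~Jerem\'ias L\'opez, M.~Saor\'in, Compactly generated t-structures on the derived category of a Noetherian ring, {\em J. Algebra} 324 (2010), 313--346.

\bibitem{AB} D.~Arinkin, R.~Bezrukavnikov, Perverse coherent sheaves, {\em Mosc. Math. J.} 10 (2010), 3--29.

\bibitem{BKP} Y.~Bae, M.~Kool, H.~Park, Counting surfaces on Calabi--Yau 4-folds I: foundations, arXiv:2208.09474.

\bibitem{Ba} A.~Bayer, Polynomial Bridgeland stability conditions and the large volume limit, {\em Geom. Topol.} 13 (2009), 2389--2425.

\bibitem{BMS} A.~Bayer, E.~Macr\`i, P.~Stellari, The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds, {\em Invent. Math.} 206 (2016), 869--933.

\bibitem{Br} T.~Bridgeland, Stability conditions on triangulated categories, {\em Ann. of Math.} 166 (2007), 317--345.

\bibitem{Br2} T.~Bridgeland, Stability conditions on K3 surfaces, {\em Duke Math. J.} 141 (2008), 241--291.

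\bibitem{CT} Y.~Cao, Y.~Toda, Curve counting via stable objects in derived categories of Calabi--Yau 4-folds, {\em Adv. Math.} 406 (2022).

\bibitem{Ch} Y.~Cheng, A remark on the full support property, arXiv:2608.14540.

\bibitem{GJL} A.~Gholampour, Y.~Jiang, J.~Lo, Stable pairs of 2-dimensional sheaves on 4-folds, arXiv preprint (2021).

\bibitem{Hu} D.~Huybrechts, {\em Fourier--Mukai transforms in algebraic geometry}, Oxford University Press (2006).

\bibitem{JLMM} M.~Jardim, J.~Lo, A.~Maciocia, C.~Martinez, Higher rank DT/PT wall-crossing in Bridgeland stability, arXiv:2503.20008.

\bibitem{LeP} J.~Le Potier, Syst\`emes coh\'erents et structures de niveau, {\em Ast\'erisque} 214 (1993).

\bibitem{Li2} C.~Li, A real reduction of stability conditions, arXiv preprint (2025).

\bibitem{Li} C.~Li, A remark on stability conditions on smooth projective varieties, arXiv:2601.22994.

\bibitem{LLL} C.~Li, Zh.~Liu, Zi.~Liu, E.~Macr\`i, A.~Perry, P.~Stellari, X.~Zhao, Stability conditions and moduli spaces on projective families, arXiv:2607.28411.

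\bibitem{Liu} Y.~Liu, Stability conditions on product varieties, {\em J. Reine Angew. Math.} 770 (2021), 135--157.

\bibitem{PT} R.~Pandharipande, R.~P.~Thomas, Curve counting via stable pairs in the derived category, {\em Invent. Math.} 178 (2009), 407--447.

\bibitem{Xu} C.~Xu, Bridgeland stability and Gieseker stability I: Limit stability, arXiv:2610.37032.

\end{thebibliography}
\end{document}
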